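\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem*{rem}{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\interior}{\mathop{\mathrm{int}}\nolimits}
\newcommand{\Th}{\mathop{\mathrm{Th}}\nolimits}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Branched coverings of spheres with smooth branch set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study branched coverings whose branch set is a smoothly embedded submanifold. We prove that every closed connected oriented manifold of dimension $n \leq 7$ is such a branched covering of $S^n$. This fails for every $n \geq 8$, so we determine the dimensions in which Alexander's theorem holds with a nonsingular branch set. The main tool is an $h$-principle, valid in all dimensions $n\geq 4$: a manifold is a (simple) branched covering of the sphere if and only if it carries the germ of one, along a codimension-$2$ submanifold, whose stable framing extends over the complement.
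\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented smooth $n$-manifold. By a \emph{branched covering} $f \colon M \to S^n$ we mean an orientation-preserving map with local models $z^j \times \id_{\R^{n-2}}$, $j \geq 1$, whose critical values form a smoothly embedded codimension-$2$ submanifold, the \emph{branch set} (see Definition \ref{def:germ}). Following Nagy \cite{nagy}, we call $f$ \emph{simple} if no two singular points have the same image.

By a theorem of Alexander \cite{alexander}, every $M$ covers $S^n$ if the branch set is allowed to be a singular subcomplex. We want to decide when the singularities of the branch set can be avoided. Our main results are the following.

\begin{thm} \label{thm:main}
Every closed connected oriented manifold of dimension $1\leq n \leq 7$ is a branched covering of $S^n$. For every $n \geq 8$ there is a closed connected oriented $n$-manifold which is not.
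\end{thm}

\begin{thm} \label{thm:spin}
Every closed connected spin manifold of dimension $1\leq n \leq 7$ is a simple branched covering of $S^n$.
\end{thm}

If $f$ has singular set $R \subset M$, then the stable framing of $S^n$ pulls back to $M \setminus R$. A \emph{formal branched covering} consists only of the germ of a branched covering along a codimension-$2$ submanifold $R$, and an extension to $M \setminus R$ of the stable framing that this germ induces near $R$ (see Definition \ref{def:formal}).

\begin{thm} \label{thm:h}
A closed connected oriented manifold of dimension $n \geq 4$ is a branched covering of $S^n$ if and only if it has a formal branched covering. It is a simple branched covering of $S^n$ if and only if it has a simple formal branched covering.
\end{thm}

\begin{rem}
The positive part of Theorem \ref{thm:main} is known for $n \leq 4$, and its negative part is known in substance (see below). In Theorem \ref{thm:h} the submanifold $R$ may be empty, which is the case of stably parallelisable manifolds. We obtain no bound on the degree, and we do not decide whether the spin condition in Theorem \ref{thm:spin} is necessary.
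\end{rem}

To prove Theorem \ref{thm:h} we extend the germ to a wrinkled map, and trade each wrinkle for a sphere of branch points of very high order. The images of these spheres cross each other and the given branch set. We remove the crossings by a $4$-dimensional move which preserves the diffeomorphism type of the source (Lemma \ref{lem:four}). The high orders allow us to repeat the move as often as necessary.

In Section \ref{sec:formal} we construct formal branched coverings from weaker data, using the quotient map ${\C}P^2 \to S^4$ of complex conjugation as a model (Theorem \ref{thm:weak}). In Section \ref{sec:app} we find such data on every manifold of dimension $5$, $6$ or $7$, by inducing its stable normal bundle from the Grassmannian $G_2/SO_4$ of associative $3$-planes.

\subsection*{Background}

Every closed oriented surface is a double branched covering of $S^2$. In dimension $3$ three sheets and a nonsingular branch set suffice, by Hilden \cite{hilden}, Hirsch \cite{hirsch} and Montesinos \cite{montesinos}. In dimension $4$ Piergallini \cite{piergallini} obtained an immersed branch surface, and Iori and Piergallini \cite{iori} an embedded one. Berstein and Edmonds \cite{be} showed that a nonsingular branch set cannot be achieved in general, and their examples have dimension at least $8$. Brand \cite{brand79} expressed the characteristic classes of a branched covering in terms of its singular set and derived further necessary conditions, see also Little \cite{little}. We know of no published answer in dimensions $5$, $6$ and $7$.

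Classifying spaces for branched coverings were constructed by Brand \cite{brand80}, and for simple ones by Nagy \cite{nagy}, who used them to compute cobordism groups. They describe branched coverings up to concordance or cobordism, and these relations forget the diffeomorphism type of the source. Theorem \ref{thm:h} keeps the source fixed, and can be seen as a converse to the bundle isomorphism behind Brand's conditions.

Several ideas below are borrowed. Wrinkled maps are due to Eliashberg and Mishachev \cite{em}, and were used in \cite{egm} to turn formal fibrations into fibrations up to cobordism. Replacing an orientation-reversing region by the complement of its image is Alexander's idea. Removing double points of a branch surface by tubes, with an unknotted sphere compensating for each tube, is modelled on \cite{iori}. Lemma \ref{lem:genus} is a version of the familiar device of removing a branch point by adding genus and writing its monodromy as a commutator.

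\section{Definitions}

Manifolds are smooth, and corners are smoothed without comment. Trivialisations of oriented bundles respect orientations. A \emph{stable framing} of a manifold is a stable trivialisation of its tangent bundle, and $S^n$ has the one given by $S^n \subset \R^{n+1}$. We identify the unit disk bundle of a normal bundle $\nu$ with a tubular neighbourhood.

\subsection{Branched coverings}

Let $\mu^j \colon O_2 \to O_2$ be the homomorphism that raises rotations to the $j^{\text{th}}$ power and fixes complex conjugation. Applying it to the transition maps of a plane bundle $\gamma$ gives a plane bundle $\mu^j\gamma$. The power map $z^j$ of $\C$ defines a fibrewise map $z^j \colon \gamma \to \mu^j\gamma$ (see \cite[Section 2]{nagy}). The twisted Euler classes satisfy $e(\mu^j\gamma) = j\,e(\gamma)$.

\begin{defin} \label{def:germ}
Let $M$ and $N$ be oriented $n$-manifolds. A \emph{branching germ} consists of closed codimension-$2$ submanifolds $R \subset M$ and $V \subset N$, a locally constant function $j \geq 2$ on $R$ (the \emph{order}), a covering $g \colon R \to V$, and a fibrewise isometry $\hat g \colon \mu^j\nu_R \to \nu_V$ over $g$, such that $\hat g \circ z^j$ preserves orientation off $R$. It is \emph{simple} if $g$ is a diffeomorphism.

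A map between closed manifolds is a (simple) \emph{branched covering} if it agrees near $R$ with the map $\hat g \circ z^j$ of a (simple) branching germ, and is an orientation-preserving local diffeomorphism elsewhere.
\end{defin}

The manifolds $R$ and $V$ may be disconnected or nonorientable. We also use the evident version of the definition for manifolds with boundary.

\subsection{Formal branched coverings}

Given $R \subset M$ and $j$, let $T^RM$ be the vector bundle which is $TM$ off $R$ and the pullback of $TR \oplus \mu^j\nu_R$ near $R$, the two being glued by the derivative of $z^j$ (compare \cite{brand79}). The differential of a branched covering $f$ extends to an isomorphism $T^RM \cong f^*TN$.

\begin{defin} \label{def:formal}
A (simple) \emph{formal branched covering} of $M$ is a (simple) branching germ from $M$ to $S^n$, together with a stable trivialisation $\Phi$ of $T^RM$ whose restriction to $R$ is pulled back from $S^n$ by $dg \oplus \hat g$.
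\end{defin}

It is enough to check the last condition up to homotopy. In particular, $V$ may be moved by an isotopy.

For a plane bundle $\gamma$, the fibre derivative of $z^j$ turns the difference $\gamma - \mu^j\gamma$ into a class $\beta_j(\gamma) \in \wt{KO}(\Th\gamma)$ on the Thom space. If $\rho \colon M \to \Th\gamma$ is transverse to the zero-section, with preimage $R$, then
\begin{equation} \label{eq:beta}
TM - T^RM = \rho^*\beta_j(\gamma).
\end{equation}
Let $U$ be the twisted Thom class. Since $H^4(MO_2;\Q) \to H^4(BO_2;\Q)$ is injective, we have rationally
\begin{equation} \label{eq:p1}
p_1(\beta_j(\gamma)) = (1-j^2)\, U\, e(\gamma).
\end{equation}

\begin{lem} \label{lem:psi}
Suppose that on some part of $M$ the order is constant and $R$ is the regular zero set of a complex function $h$. Then $h$ determines there, by a local construction, a stable isomorphism $\psi_h \colon T^RM \to TM$. Over $R$ it is the identity of $TR$, and it identifies $\mu^j\nu_R$ with $\nu_R$ through the trivialisations given by $dh$.
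\end{lem}

\begin{proof}
Off $R$ use $\id \oplus h^{j-1} \colon T^RM \oplus \C \to TM \oplus \C$. Near $R$, on the sum of the normal plane and $\C$, this is $\mathrm{diag}(u^{1-j}, u^{j-1})$ up to positive factors, where $u = h/|h|$. Extend over $R$ by a fixed null-homotopy of this loop in $SU_2$.
\end{proof}

\subsection{Strands and wrinkles}

\begin{defin}
A \emph{strand} of order $b$ of a map $f \colon X \to Y$ between manifolds of equal dimension is a closed codimension-$2$ submanifold $\wt C \subset X$, not necessarily connected, with a tubular neighbourhood $\wt C \times D^2 \subset X$ and an embedding $\wt C \times D^2 \subset Y$ in which $f = \id \times z^b$. We denote its image by $C$, and call the projection to $D^2$ near $C$ its \emph{normal coordinate}.
\end{defin}

Different strands are disjoint in $X$, but their images may meet. We can move the image of one strand by a small isotopy, by composing $f$ on its tubular neighbourhood with a diffeomorphism. If $b$ is odd, then the loop $z^{b-1}$ is null-homotopic in $SO$. So a fixed null-homotopy changes $df$ near $\wt C$ into a stable isomorphism $\bar d f$, the \emph{regularised differential}.

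For $b = 2c-1$ fix a simple branched covering $q_b \colon D^2 \to D^2$ which is $z^b$ near the boundary and has two singular points, both of order $c$. (Start from a polynomial with derivative $b(z^2-\varepsilon^2)^{c-1}$.) To \emph{split} a strand of order $b$ is to replace $\id \times z^b$ by $\id \times q_b$. The result is a strand of order $c$.

\begin{defin}
The \emph{standard wrinkle} is the germ along the unit ball $D^n$ of the map
\[
\omega \colon \R^{n-1} \times \R \to \R^{n-1} \times \R, \qquad \omega(y,t) = \bigl(y,\ t^3 + 3(|y|^2-1)t\bigr).
\]
It maps $D^n$ homeomorphically onto a lens $\Lambda$ with rim $S^{n-2} \times 0$. A map between $n$-manifolds is \emph{wrinkled} if it is a local diffeomorphism outside finitely many disjoint balls, near each of which it equals $\omega$ in suitable charts. Its regularised differential $\bar d$ is obtained by replacing the entry $3(t^2+|y|^2-1)$ of $d\omega$ by a positive function near $D^n$.
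\end{defin}

\begin{thm}[Eliashberg--Mishachev \cite{em}] \label{thm:em}
Let $X$ be a compact $n$-manifold and $Y$ an $n$-manifold. Let $\varphi \colon TX \to TY$ be a fibrewise isomorphism covering $F$, which equals $dF$ near a closed set containing $\partial X$. Then $(F,\varphi)$ is homotopic, relative to this set, to $(F_1, \bar d F_1)$ with $F_1$ wrinkled. The map $F_1$ can be chosen $C^0$-close to $F$ and with arbitrarily small wrinkles.
\end{thm}

\section{Realising formal branched coverings}

In this section we prove Theorem \ref{thm:h}.

\subsection{Adding sheets}

Suppose that $f \colon M \to S^n$ is an orientation-preserving local diffeomorphism along an $(n-1)$-disk $\wt S$, and maps it diffeomorphically onto $S$. Cut $M$ along $\wt S$, cut $b-1$ copies of $S^n$ along $S$, and reglue cyclically. This creates a strand of order $b$ with image $\partial S$. The source is still $M$, because the cyclic covering of $S^n$ branched along an unknotted sphere is $S^n$. We call this \emph{adding $b-1$ sheets along the slit $\wt S$}. Extra sheets can also absorb a wrinkle.

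\begin{lem} \label{lem:trade}
Let $U$ and $O$ be rotationally symmetric open balls around $D^n$ and $\Lambda$, and let $b \geq 2$. Consider the disjoint union of $\omega|_U$ and $b-1$ copies of $\id_O$. This map and its source can be changed, close to $D^n$ and the copies of $\Lambda$, into a map
\[
U \mathbin{\#} O \mathbin{\#} \cdots \mathbin{\#} O \to \R^n
\]
which is an orientation-preserving local diffeomorphism except for one strand of order $b$. The image of this strand is the rim of $\Lambda$.
\end{lem}

\begin{proof}
Glue $U \setminus \interior D^n$ to $O \setminus \interior \Lambda$ by $\omega|_{\partial D^n}$. At a fold point of $\omega$ the first piece maps to the inner side of $\partial\Lambda$ and the second to the outer side, so the glued map is a local homeomorphism there. Along the rim it has local degree $2$. Now cut along the upper half of the gluing sphere, and insert cyclically the other $b-2$ copies of $O$, cut along the upper half of $\partial\Lambda$. The local degree along the rim becomes $b$.

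Everything is obtained by rotating a map from a surface to the half-plane with coordinates $(|y|,t)$. Give this surface the smooth structure in which the map is $z^b$ at its one singular point and a local diffeomorphism elsewhere. The surface is built by gluing disks along boundary arcs. So it is a disk, whose boundary consists alternately of $b$ arcs on the axis and the $b$ original ends. The rotationally symmetric connected sum has the same description, so the two sources are diffeomorphic relative to their ends.
\end{proof}

We call this \emph{trading} the wrinkle for a strand.

\subsection{Separating strands}

Write $D^4 = D^2 \times D^2$, with coordinates $(z,w)$. Let $p, q \colon D^2 \to D^2$ be simple branched coverings with two singular points each. Let their orders be $a \geq 2$ and $a' \geq 3$ for $p$, and both equal to $c \geq 3$ for $q$. The branch set of $P = p \times \id$ consists of two disks $A$ and $A'$, of orders $a$ and $a'$. We may assume that $A = \{z=0\}$. The branch set of $Q = \id \times q$ consists of two disks $B_+$ and $B_-$. We give $A'$ and $B_-$ the reversed orientations and the conjugate normal coordinates.

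\begin{lem} \label{lem:four}
There are simple branched coverings $P', Q' \colon D^4 \to D^4$, equal to $P$ and $Q$ near the boundary, with the following properties.

(a) The branch set of $P'$ is $\Sigma \sqcup A'$, where $\Sigma$ has order $a$. The branch set $B$ of $Q'$ has order $c$, and $\Sigma \cap B = \emptyset$.

(b) The branch surfaces are oriented, and the given trivialisations of the normal bundles of the singular surfaces extend from the boundary.

If $a = a'$, then instead of (a) we can arrange that the two branch sets are disjoint and have orders $a$ and $c$.
\end{lem}

\begin{proof}
The monodromy group of $p$ is generated by two cycles whose supports have one common point. The commutators of their nontrivial powers are $3$-cycles through this point, and these generate the alternating group. The same holds for $q$. So loops in the complement of both branch sets, even loops in $\partial D^4$, realise every pair of even permutations. Since $\deg p \geq a+2$, any two $a$-cycles are conjugate by an even permutation, and similarly for $c$-cycles and $q$.

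Choose disjoint small balls $O_P$ and $O_Q$ away from both branch sets. Add to the branch set of $P$ an unknotted $2$-sphere in $O_P$, with monodromy an $a$-cycle $\tau$. This replaces $a$ balls of the source by a copy of $S^4$ with $a$ holes, so the source becomes
\[
X = D^4 \mathbin{\#} (a-1)(S^1 \times S^3).
\]
In the same way add to $Q$ a sphere of order $c$ in $O_Q$.

The points $x_\pm = A \cap B_\pm$ have opposite signs. Join small balls around them by an embedded arc $\alpha$ in the complement of the branch sets, which passes once through each of $O_P$ and $O_Q$, crossing the $3$-disk bounded by the new sphere once. Let $\sigma_\pm$ be the monodromy of $P$ around the oriented meridian of $A$ at $x_\pm$. By the first paragraph we can choose the three parts of $\alpha$ outside $O_P \cup O_Q$ such that
\begin{itemize}
\item when $\sigma_+$ is transported along $\alpha$ up to $O_P$, its support has exactly $a-1$ points in common with that of $\tau$,
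\item transport along the whole of $\alpha$ takes $\sigma_+$ to $\sigma_-$,
\end{itemize}
and such that the two analogous conditions hold for $Q$.

Let $\Omega \cong D^3 \times [0,1]$ be the union of the two balls around $x_\pm$ and a thin neighbourhood of $\alpha$. As the signs are opposite, the oriented branch sets meet $\partial\Omega$ in $\partial(L \times [0,1])$, where $L \subset D^3$ is an oriented Hopf link. Inside $\Omega$ replace them by $L \times [0,1]$. By the second condition both coverings extend over $\Omega$, each branched along its own annulus. This defines $P'$ and $Q'$, and (a) holds.

We have to identify the sources, and it is enough to treat $P'$. Before the replacement, the singular component $H \subset X$ of the preimage of $\Omega$ consists of two balls joined by $a$ one-handles. Its boundary is filled instead by the cyclic covering $H'$ of $\Omega$ branched along the annulus. The two old disks and the annulus form an unknotted sphere in the double of $\Omega$, so $H \cup_\partial H' \cong S^4$.

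The group $\pi_1(X)$ is the fundamental group of a graph with two vertices and edges $e_i$, indexed by the support of $\tau$. The lift of $\alpha$ that enters $O_P$ on the sheet $i$ contributes the loop $e_i e_{\tau(i)}^{-1}$ (with a suitable choice of direction), and any $a-1$ of these $a$ loops form a free basis. By the first condition $a-1$ of the handles of $H$ contribute such loops, and the last one contributes the trivial loop. So $\pi_1(H) \to \pi_1(X)$ is an isomorphism. Homotopic graphs in a $4$-manifold are isotopic, therefore $H$ is isotopic to the standard handlebody, and $X \setminus \interior H \cong D^4 \mathbin{\#} H_0$ with $H_0 \cong H$. Every diffeomorphism of $\partial H$ extends to $H$ by Laudenbach and Po\'enaru \cite{lp}, so $H_0 \cup_\partial H' \cong S^4$. Hence the source of $P'$ is diffeomorphic to $D^4$ relative to the boundary.

The boundary circles of one branch set and their push-offs have pairwise linking number $0$. So every component of a branch surface has relative normal Euler number $0$. This number is $a$, $a'$ or $c$ times that of the singular surface above it, which proves (b).

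If $a = a'$, then we repeat the construction for the two points of $A' \cap B$.
\end{proof}

\begin{prop} \label{prop:separate}
Let $f \colon M \to S^n$ have $m$ strands, each with an order of the form $2^r+1$, $r \geq m$. Then $f$ can be changed near them so that they are replaced by a single strand, whose image is arbitrarily close to the union of their images.
\end{prop}

\begin{proof}
Splitting changes the order $2^r+1$ into $2^{r-1}+1$, so we may assume that all orders are $b = 2^m+1$. Suppose that $m \geq 2$. Make the images of two strands transverse, with intersection $Z$. After shrinking and rescaling, their tubular neighbourhoods meet in $Z \times D^4$, where $z$ and $w$ are the two normal coordinates.

Split all the strands. Over $Z \times D^4$ the map $f$ is now $\id_Z \times P$ near the first strand and $\id_Z \times Q$ near the second, with $p = q = q_b$. Replace these by $\id_Z \times P'$ and $\id_Z \times Q'$ from the last sentence of Lemma \ref{lem:four}. By (b) we obtain two strands with disjoint images, which we count as one. There are now $m-1$ strands of order $2^{m-1}+1$, and we continue by induction.
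\end{proof}

\subsection{Proof of Theorem \ref{thm:h}}

A branched covering determines a formal one. Conversely, let a formal branched covering be given. For each component of $R$ we can take a separate copy of its image and move it into its own ball in $S^n$. So we may assume that $j$ is constant over each component of $V$. Let $k$ be the maximal degree of $g$.

We will extend the germ to a map whose other singularities are strands, and then separate these from $V$. We cannot split $R$, since its order may be $2$ and its normal bundle may have no section. Instead we add sheets along slits which run parallel to small pieces of $R$. (If $R$ is empty, only Steps 2 and 5 are needed.)

\smallskip
\emph{Step 1. Directions for the slits.} There are finitely many closed disks $U_\alpha \subset V$ whose interiors cover $V$, a colouring of them with $s$ colours, larger closed disks $U_\alpha^*$, and unit sections $\theta_\alpha$ of $\nu_V$ over $U_\alpha^*$, such that
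\begin{itemize}
\item different disks of the same colour are disjoint,
\item $U_\beta \subset \interior U_\alpha^*$ if $U_\alpha$ and $U_\beta$ belong to a chain of at most $s$ disks in which consecutive ones meet,
\item $\theta_\alpha(x) \neq \theta_\beta(x)$ whenever $\alpha \neq \beta$ and both are defined.
\end{itemize}
Indeed, fix a metric on $V$ and a metric connection on $\nu_V$. Take the balls of radius $2r$ around a maximal $r$-separated set. For small $r$ the number $s$ can be chosen independently of $r$. Let $U_\alpha^*$ have radius $5sr$. Each of these meets a bounded number of the others. Define $\theta_\alpha$ by radial parallel transport of a unit vector at the centre. On an overlap the angle between two such sections varies by an amount that tends to $0$ with $r$. So for small $r$ the vectors can be chosen one after the other.

\smallskip
\emph{Step 2. Wrinkling.} Since $SO/SO_{n+1}$ is $n$-connected, $\Phi$ reduces, relative to a neighbourhood of $R$, to a fibrewise isometry $T^RM \oplus \R \to \R^{n+1}$. The image of the last unit vector is a map $M \to S^n$ extending the germ. Off $R$ it is covered by a fibrewise isomorphism $TM \to TS^n$, which is its differential near $R$. Apply Theorem \ref{thm:em} outside a tubular neighbourhood of $R$. Choose the wrinkles so small that the image of each meets $V$ inside the interior of a single $U_\alpha$. Let $m$ be their number, and put
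\[
b = 2^{m(k+1)+1}+1.
\]
Trade each wrinkle for a strand of order $b$, using $b-1$ new copies of $S^n$ in Lemma \ref{lem:trade}. We get a map $f \colon M \to S^n$ whose singular set consists of $R$ and strands $\wt C_1, \ldots, \wt C_m$, with normal coordinates $w_i$.

After small isotopies of the strands, and shrinking $\nu_V$, we may assume the following. Each $C_i$ is transverse to $V$, the submanifolds $Z_i = C_i \cap V$ are in general position, $C_i$ meets $\nu_V$ in the fibres over $Z_i$, and $w_i$ is constant on the fibres near $Z_i$.

From now on let $U_i$ be a disk of Step 1 whose interior contains $Z_i$, and let $U_i^*$ and $\theta_i$ belong to it. A disk may be used several times, and then we rotate the copies of its section slightly to keep them pairwise different. Number the strands so that the colour of $U_i$ is non-decreasing. Let $I(i)$ be the set of those $l$ for which there is a sequence $i = i_0 < \cdots < i_t = l$, $t \geq 0$, such that consecutive disks meet. Such a sequence involves at most $s$ different disks, so
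\begin{equation} \label{eq:nest}
\begin{gathered}
U_i \subset \interior U_l^* \quad \text{if } l \in I(i), \\
I(l) \subseteq I(i) \setminus \{i\} \quad \text{if } i<l \text{ and } U_i \cap U_l \neq \emptyset.
\end{gathered}
\end{equation}

\smallskip
\emph{Step 3. The slits.} Identify $U_l^*$ with the unit disk, and let
\[
S_l = \{\, r\theta_l(x) \mid (6r-3)^2 + |x|^2 \leq 1 \,\} \subset \nu_V.
\]
These are disjoint $(n-1)$-disks that miss $V$. For each sheet of $R$ over $U_l^*$ choose one of the $j$ lifts of $S_l$ to $\nu_R$, and add $b-1$ sheets along it. We keep the notation $f$. This creates at most $mk$ \emph{slit strands} of order $b$.

For $x \in U_i$ and $I \subseteq I(i)$ consider the tree in the fibre of $\nu_V$ over $x$ which consists of $0$ and the segments from $0$ to the inner ends of the slits $S_l$, $l \in I$. Let $D_i^+(x)$ and $D_i^-(x) \subset \interior D_i^+(x)$ be thin disks around the trees of $I(i)$ and $I(i) \setminus \{i\}$. They form disk bundles $D_i^\pm$ over $U_i$. We make them thinner as $i$ increases, so that by \eqref{eq:nest}
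\begin{equation} \label{eq:disks}
D_l^+ \subset D_i^- \quad \text{over } U_i \cap U_l, \quad \text{if } i<l.
\end{equation}

For each point of $g^{-1}(x)$, the components $\wt D_i^\pm$ of $f^{-1}(D_i^\pm(x))$ that contain it are disks. The smaller one is mapped with degree $a_i = j + (b-1)(|I(i)|-1)$. The larger one contains exactly one further singular point, of order $b$. Since $U_i$ is contractible, we can trivialise all these bundles so that the following holds. On every sheet the maps $\wt D_i^+ \to D_i^+(x)$ agree, outside the interior of $\wt D_i^-$, with one fixed simple branched covering $p_i \colon D^2 \to D^2$. It has two singular points, of orders $a_i$ and $b$, and it is $z^{a_i}$ on $\wt D_i^-$.

\smallskip
\emph{Step 4. Separating the strands from $V$.} Let $\cD_i$ be the union of $V$ and the $D_l^+$ with $l>i$. Let $\wt\cD_i \subset M$ be the union of $R$ and the $\wt D_l^+$ with $l>i$. Both are spaces over $V$. For $0 \leq i \leq m$ we construct maps $f_i \colon M \to S^n$, closed $(n-2)$-manifolds $V_i$, maps $\rho_i \colon V_i \to V$, and embeddings $\rho_i^*\cD_i \subset S^n$ and $\rho_i^*\wt\cD_i \subset M$ with the following properties.
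\begin{enumerate}
\item[(I1)] On $\rho_i^*\wt\cD_i$ the map $f_i$ is the pullback of $f$. Along $\rho_i^*R$ it is a branching germ with branch set $V_i$.
\item[(I2)] Elsewhere $f_i$ is an orientation-preserving local diffeomorphism, except for
\begin{itemize}
\item at most $mk$ slit strands of order $b$, whose images meet $\rho_i^*\cD_i$ exactly in the pullback of $\cD_i \cap \bigcup_l \partial S_l$,
\item $i$ strands of order $(b+1)/2$, whose images miss $\rho_i^*\cD_i$,
\item the unchanged strands $\wt C_l$, $l>i$.
\end{itemize}
\item[(I3)] For $l>i$ the submanifold $C_l$ meets $\rho_i^*\cD_i$ exactly in the part over $\rho_i^{-1}(Z_l)$, near which $w_l$ is the pullback of $w_l|_V$. The sets $\rho_i^{-1}(Z_l)$ are cut out transversely and are in general position.
\end{enumerate}
We start with $f_0 = f$ and $\rho_0 = \id$.

Suppose that stage $i-1$ is constructed, and let $Z = \rho_{i-1}^{-1}(Z_i)$. Choose a thin neighbourhood $Z \times D^2 \subset V_{i-1}$ over $U_i$, whose second coordinate $w$ is a multiple of $w_i$, such that for $l>i$ the function $w_l$ is constant on the disks near its zero set. To obtain it, lift the radii of $D^2$ along a complement of $\ker dw_i$ that lies in $\ker dw_l$ near the zero set of each $w_l$. Such complements exist locally by general position, and can be patched by a partition of unity.

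The bundle $D_i^+$ over this neighbourhood is a subset $Z \times D^4 \subset S^n$, which meets $V_{i-1}$ in $Z \times A$. Split $\wt C_i$ inside $\{|w|<1\}$, and apply Lemma \ref{lem:four} to $p = p_i$ and $q = q_b$. Near $\wt C_i$ replace $\id_Z \times Q$ by $\id_Z \times Q'$.

On each sheet of $\wt D_i^+$ the map $f_{i-1}$ differs from $\id_Z \times P$ only in that $z^{a_i}$ is replaced by a family of maps $f_{x,w} \colon \wt D_i^- \to D_i^-$, where $(x,w) \in Z \times A$. Extend the tubular neighbourhood $A \times D_i^-$ from the boundary to one of $\Sigma$, which misses $B$ and $A'$ and over which $P'$ is $\id_\Sigma \times z^{a_i}$ near its singular set. This is possible by Lemma \ref{lem:four}(b). On each sheet put in $\id_Z \times P'$, and then over $(x,y) \in Z \times \Sigma$ replace $z^{a_i}$ by $f_{x,w(y)}$. This defines $f_i$.

Let $V_i$ be $V_{i-1}$ with $Z \times A$ replaced by $Z \times \Sigma$, and let $\rho_i$ be the composition of $\rho_{i-1}$ with the map given there by $(x,y) \mapsto (x,w(y))$. By \eqref{eq:disks}, over $U_i$ we have $\cD_i \subset D_i^-$ and $\cD_{i-1} = D_i^+$. So the tubular neighbourhoods of $\Sigma$ and of its singular preimages give the required embeddings, and (I1) holds. The slit strands inside $\wt D_i^-$ are pulled back together with their normal coordinates, and the others are unchanged. The set $\rho_i^*\cD_i$ lies in $\rho_{i-1}^*\cD_{i-1}$, and it misses the image of the modified $i^{\text{th}}$ strand because $\Sigma \cap B = \emptyset$. This gives (I2). Finally, on $Z \times D^4$ each $w_l$, $l>i$, depends only on the point of $Z$ near its zero set, which gives (I3).

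\smallskip
\emph{Step 5. Conclusion.} The map $f_m$ has at most $m(k+1)$ strands. Their orders are $b$ or $(b+1)/2$, and their images miss $V_m$. By Proposition \ref{prop:separate} we can replace them by one strand whose image misses $V_m$. The result is a branched covering. If $g$ is a diffeomorphism, then so is $\rho_m^*R \to V_m$, and the branched covering is simple. \qed

\section{Constructing formal branched coverings} \label{sec:formal}

A formal branched covering includes an actual covering $g \colon R \to V$. We now show that for one particular $V$ an arbitrary map is sufficient. In this section $n \geq 5$.

\subsection{Surfaces in the $4$-disk}

Let $\Sigma$ be a closed connected nonorientable surface. Plane bundles over $\Sigma$ with oriented total space are classified by their Euler numbers. The projective plane embeds in $D^4$ with normal Euler number $\pm 2$, and Euler numbers add under connected sum. So each of the following surfaces has one embedding in $D^4$ with Euler number $e$, and another with Euler number $je$:
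\begin{equation} \label{eq:blocks}
\#^3 {\R}P^2 \text{ with } j=3,\ e = \pm 2, \qquad \#^4 {\R}P^2 \text{ with } j=2,\ e = \pm 4.
\end{equation}
We call the first embedding, with the order $j$, a \emph{block}. By \eqref{eq:beta} and \eqref{eq:p1} the blocks contribute $\mp 16$ and $\mp 12$ to $p_1(TS^4 - T^\Sigma S^4)$. Recall that $p_1$ is injective on $\wt{KO}(S^4)$.

\begin{lem} \label{lem:gauge}
(a) Let $\xi$ be a plane bundle over a closed connected nonorientable surface $\Sigma$, with a stable trivialisation of $T\Sigma \oplus \xi$. Every change of this trivialisation by an element of $[\Sigma,SO] = H^1(\Sigma;\Z_2)$ is induced by an automorphism of $\xi$.

(b) Along a block there is a simple branching germ with values in $D^4$ which induces any given stable trivialisation of $T^\Sigma D^4|_\Sigma$.
\end{lem}

\begin{proof}
Homotopy classes of fibrewise rotations of $\xi$ form the twisted cohomology group $H^1(\Sigma;\Z_w)$, and they act on trivialisations through reduction modulo $2$. The reduction is surjective, because $H^2(\Sigma;\Z_w) \cong \Z$ has no torsion. For (b) use the second embedding in \eqref{eq:blocks}, and correct $\hat g$ by (a).
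\end{proof}

\subsection{Removing the branching of $g$}

\begin{lem} \label{lem:genus}
Suppose that $M$ has the data of Definition \ref{def:formal}, except that $g \colon R \to V$ is a local diffeomorphism only outside finitely many strands of order $5$, and $dg$ is replaced by $\bar d g$. Suppose that the images $Z_i$ of the strands are in general position. Suppose also that each $Z_i$ has a neighbourhood over which $j$ is constant, and $\nu_V$ and $\nu_R$ have trivialisations in which $\hat g$ is the identity. Then $M$ has a formal branched covering.
\end{lem}

\begin{proof}
We remove the strands one at a time. Let $Z = Z_1$. As in Step 4 above, choose a thin neighbourhood $Z \times D^2 \subset V$ on whose disks the other normal coordinates are constant near their zero sets. Split the first strand. The two regularised differentials are homotopic, as $\pi_2(SO) = 0$. Now $g^{-1}(Z \times D^2)$ consists of a part $Z \times D^2$ on which $g = \id \times q_5$, and a part $Z' \times D^2$ on which $g = g' \times \id$.

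Using the given trivialisations, thicken these to $Z \times D^4 \subset S^n$ and $N = (Z \sqcup Z') \times D^4 \subset M$. Let $Q'$ and $\Sigma$ be given by Lemma \ref{lem:four}(a) for $q = q_5$ and $a=a'=3$, and define two maps $N \to Z \times D^4$ by
\[
G = (\id \times Q) \sqcup (g' \times \id), \qquad G' = (\id \times Q') \sqcup (g' \times \id).
\]
Then $R \cap N$ is the zero set of $z \circ G$, and it is a deformation retract of $N$. So we may assume that on $N$ the trivialisation $\Phi$ is pulled back from $S^n$ by $\bar d G \circ \psi_{z \circ G}$ (see Lemma \ref{lem:psi}).

Since $\Sigma$ is oriented, it is the regular zero set of a function $h \colon D^4 \to \C$ which equals $z$ near the boundary. In $V$ replace $Z \times A$ by $Z \times \Sigma$, and in $N$ replace $R$ by the zero set of $h \circ G'$. Let the new $g$ be the restriction of $G'$, and let $\hat g$ be the identity in the trivialisations given by $h \circ G'$ and $h$. Let the new $\Phi$ be pulled back by $\bar d G' \circ \psi_{h \circ G'}$. Here $\bar d Q'$ is defined by Lemma \ref{lem:four}(b), since $Q'$ has order $3$. All these data agree with the old ones near $\partial N$, and $\Phi$ is induced by $\bar d g \oplus \hat g$ over the new $R$.

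As $\Sigma$ misses the branch set of $Q'$, the first strand has disappeared. The other strands and the normal bundles are pulled back from the old ones by the projection $Z \times \Sigma \to Z \times A$. So the hypotheses still hold.
\end{proof}

\subsection{Weak branched coverings}

Let $\gamma_0$ be the normal bundle of ${\R}P^2 \subset {\C}P^2$. The quotient map ${\C}P^2 \to S^4$ of conjugation is a branched covering, whose branch set is a projective plane with normal bundle $\mu^2\gamma_0$. Let $\lambda$ be the universal line bundle, and let $\gamma = \gamma_0 \otimes \lambda$ over ${\R}P^2 \times {\R}P^\infty$. Note that $\mu^2\gamma = \mu^2\gamma_0$.

\begin{defin}
A \emph{weak branched covering} of $M$ consists of
\begin{itemize}
\item a closed codimension-$2$ submanifold $R = R_1 \sqcup R_2$, with order $2$ on $R_1$,
\item a map $R_1 \to {\R}P^2 \times {\R}P^\infty$ and a bundle map $\nu_{R_1} \to \gamma$ over it,
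\item a branching germ to $S^n$ along $R_2$,
\item a stable trivialisation $\Phi$ of $T^RM$, which over $R_2$ is induced by the germ.
\end{itemize}
\end{defin}

\begin{thm} \label{thm:weak}
If $M$ has a weak branched covering, then it has a formal one.
\end{thm}

\begin{proof}
\emph{Step 1. Twisted maps.} Let $V = {\R}P^2 \times S^{n-4} \subset D^4 \times S^{n-4} \subset S^n$, with normal bundle $\mu^2\gamma_0$ and a product metric. The branch sets of all germs that occur below are kept in disjoint balls away from $V$. Let $W$ be the total space of the pullback of $\gamma_0$ to $V$. The fibrewise map $z^2$ gives a map $\pi \colon W \to S^n$ onto a neighbourhood of $V$, and we orient $W$ by $\pi$.

A \emph{twisted map} $N \to W$ is a map from a double covering of $N$ to $W$ which takes the deck transformation to $-1$. Locally it is a map $F \colon N \to W$ defined up to sign, so its compositions with $\pi$ and with the projection to $V$ are ordinary maps.

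Let $N$ be a closed tubular neighbourhood of $R_1$. Deform the given map $R_1 \to {\R}P^2 \subset V$ into a finite-to-one map $g$. The bundle map to $\gamma$ gives a fibrewise linear twisted map $F \colon N \to W$ over $g$. Since $T^RM|_{R_1} = TR_1 \oplus g^*\nu_V$, the trivialisation $\Phi$ determines a stable isomorphism $TR_1 \cong g^*TV$. Add to it the isomorphism of the normal bundles. As $N$ has the homotopy type of an $(n-2)$-complex, the sum destabilises to an equivariant fibrewise isomorphism $\varphi \colon TN \to TW$ covering $F$. By construction:
\begin{itemize}
\item[$(*)$] $F(\partial N)$ misses the zero-section. The stable framing along $\partial N$ pulled back by $d\pi \circ \varphi$ extends over $M \setminus (\interior N \cup R_2)$, and the extension is induced by the germ near $R_2$.
\end{itemize}
All modifications below preserve $(*)$.

\smallskip
\emph{Step 2. Wrinkling.} Since $g$ is finite-to-one, there is a $\delta>0$ such that the double covering of $N$ is trivial over every ball of radius $10\delta$ in $V$. We take $\delta$ small compared with $1$ and with the injectivity radius.

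Triangulate $N$. Near any one simplex a twisted map is an ordinary map. So we can apply the relative $C^0$-dense $h$-principle for immersions near polyhedra of positive codimension \cite{embook} simplex by simplex, and make $F$ a local diffeomorphism with $\varphi = dF$ near the $(n-1)$-skeleton. Then we apply Theorem \ref{thm:em} in each $n$-simplex. We obtain a wrinkled twisted map $F_1$ which is $\delta$-close to $F$, and whose wrinkles have images of diameter less than $\delta$. We call a wrinkle \emph{relevant} if its image meets the zero-section.

\smallskip
\emph{Step 3. Spare sheets.} To trade the relevant wrinkles we need further sheets that map to $W$. We obtain them from a weak branched covering of $S^n$.

Let $e_0 = \pm 1$ be the Euler number of $\gamma_0$. Let $\Sigma = \Sigma_1 \sqcup \Sigma_2 \subset D^4$ consist of two blocks of order $2$, with Euler numbers $4e_0$ and $-4e_0$. Their contributions to $p_1$ cancel, so $T^\Sigma D^4$ has a stable trivialisation $\Phi_0$ which is standard near the boundary. Along $\Sigma_2$ take the germ of Lemma \ref{lem:gauge}(b).

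Let $\Delta \subset {\R}P^2$ be a disk. Let $g_0 \colon \Sigma_1 \to {\R}P^2$ be a map of twisted degree $4$ which takes four disjoint M\"obius bands diffeomorphically onto ${\R}P^2 \setminus \interior\Delta$, and the remaining planar surface into $\Delta$. Then $\mu^2\nu_{\Sigma_1} \cong g_0^*\mu^2\gamma_0$. By Lemma \ref{lem:gauge}(a) we can choose this isomorphism so that over the bands, together with $dg_0$, it pulls the framing of $D^4$ back to $\Phi_0$. Its two local square roots define a double covering of $\Sigma_1$ and a bundle map $\nu_{\Sigma_1} \to \gamma$. The double covering is trivial on the planar part, whose boundary circles bound the bands.

Multiply everything by $S^{n-4}$, and extend the framing from $D^4 \times S^{n-4}$ to $S^n$ in the standard way. Apply the construction of Step 1 with $g = g_0 \times \id$. Over the complement of $\Delta$ we may take $\varphi = dF$, and $F$ is a local diffeomorphism there. Wrinkle relative to this part, as in Step 2. After enlarging $\Delta$ slightly, all wrinkles lie over $\Delta$. Let $r$ be their number.

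Now let $\Delta' \subset {\R}P^2$ be any small round disk, and choose disjoint disks $\Delta_1, \ldots, \Delta_{4r+1}$ in it. For each $l$ choose a diffeomorphism of ${\R}P^2$, isotopic to the identity, which takes $\Delta$ into $\Delta_l$ without increasing distances in $\Delta$. Lift the isotopy to fibrewise isometries of $W$, and compose the twisted map with the end of the lift. This gives $4r+1$ copies of our structure on $S^n$.

Trivialise their double coverings over $\Delta'$, so that there they are ordinary maps to $W$. Over $\Delta_l$, every copy other than the $l^{\text{th}}$ has a sheet which is mapped diffeomorphically onto the unit disk bundle of $W$. Trade each relevant wrinkle of the $l^{\text{th}}$ copy for a strand of order $5$, using such sheets of four other copies. There are enough copies to use each of them at most once for a given $l$, and trades for different $l$ do not interfere.

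We call the result a \emph{reservoir}. Its components are connected sums of copies of $S^1 \times S^{n-1}$ (or spheres). It has no relevant wrinkles, and its strands project to sets of diameter less than $\delta$ in $V$. It still has a full sheet over every small ball of $V$ that misses $\Delta' \times S^{n-4}$. Its double covering is trivial over every disk of ${\R}P^2$ that contains $\Delta'$.

\smallskip
\emph{Step 4. Conclusion.} For each relevant wrinkle of $F_1$ take four new reservoirs with $\Delta'$ far from its projection, and use one sheet of each to trade the wrinkle for a strand of order $5$. Discard the components that are not attached to $M$. We obtain a connected sum $M'$ of $M$ with copies of $S^1 \times S^{n-1}$, and a twisted map $F'$ on a compact part $N' \subset M'$. It satisfies $(*)$ and has no relevant wrinkles.

The double covering of $N'$ is trivial over every ball $B \subset V$ of radius $2\delta$. Indeed, over the concentric ball of radius $4\delta$ it is trivial on $N$ and on each reservoir. This larger ball contains the projection of every wrinkle of $F_1$ whose projection meets $B$. Each reservoir is attached only once, so the trivialisations can be matched.

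Move the strands slightly, as in Step 2 of the proof of Theorem \ref{thm:h}, so that they are unions of fibres near the zero-section, and meet it in submanifolds $Z_i$ in general position. Let $R_1'$ be the preimage of the zero-section. It is a closed manifold, and $F'$ restricts to a map $R_1' \to V$ which is a local diffeomorphism outside strands of order $5$ with images $Z_i$. The normal derivative of $F'$ gives $\hat g$. Pull back the framing of $S^n$ to $N' \setminus R_1'$ by $d\pi \circ \bar d F'$, and extend it by $(*)$. Each $Z_i$ lies in the interior of a ball of radius $2\delta$, over which both $\gamma_0$ and the double covering are trivial. So Lemma \ref{lem:genus} applies, and $M'$ has a formal branched covering.

By general position the circles $S^1 \times \mathrm{pt}$ of the new summands miss its singular set. Do surgery on them, with normal framings for which the stable framing extends. With either framing this surgery removes the summand, so we get a formal branched covering of $M$.
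\end{proof}

\section{Applications} \label{sec:app}

It remains to prove Theorems \ref{thm:main} and \ref{thm:spin}. We first reduce them to homotopy theory. Let $X = \Th\gamma$, where $\gamma = \gamma_0 \otimes \lambda$ as above, and let $\beta = \beta_2(\gamma)$.

\begin{prop} \label{prop:criterion}
Let $5 \leq n \leq 7$, and let $\sigma \in \wt{KO}(S^4)$ have $p_1(\sigma)$ divisible by $4$. If $TM$ is stably induced from $\beta \vee \sigma$ by a map $M \to X \vee S^4$, then $M$ is a branched covering of $S^n$. If the map takes values in $S^4$, then $M$ is a simple branched covering of $S^n$.
\end{prop}

\begin{proof}
As $\gcd(16,12) = 4$, there is a disjoint union $\Sigma \subset D^4$ of blocks with $TS^4 - T^\Sigma S^4 = \sigma$. By transversality the map gives a submanifold $R_1$ with a bundle map $\nu_{R_1} \to \gamma$, and a subset $Y \times D^4 \subset M$ disjoint from it, the preimage of a disk in $S^4$. Let $R_2 = Y \times \Sigma$. By \eqref{eq:beta} the bundle $T^RM$ has a stable trivialisation $\Phi$. Since $D^4$ is contractible, we may assume that over $Y \times D^4$ it is the sum of a stable framing $\Phi_Y$ of $Y$ and a trivialisation $\Phi_0$ of $T^\Sigma D^4$.

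We have $\dim Y \leq 3$ and $2\dim Y < n$. So $Y$ embeds in $S^n$, and every stable trivialisation of its rank-$4$ normal bundle comes from an actual one. Therefore there is an embedding $Y \times D^4 \subset S^n$ that induces $\Phi_Y$. The product of $\id_Y$ with the germs of Lemma \ref{lem:gauge}(b), placed in disjoint balls of $D^4$, is a simple germ along $R_2$ that induces $\Phi$. So $M$ has a weak branched covering, which is a simple formal one if $R_1$ is empty. Now apply Theorems \ref{thm:weak} and \ref{thm:h}.
\end{proof}

\subsection{Tangent bundles in dimension at most $7$}

Let $\cG = G_2/SO_4$ be the $8$-manifold of associative $3$-planes in $\R^7$ (see \cite{hl}), and let $E$ be its tautological oriented bundle. The complement $E^\perp$ is associated with the $SO_4$-bundle $G_2 \to \cG$. Every $2$-plane lies in exactly one associative plane, so the oriented frame bundle of $E$ is the Stiefel manifold $V_2(\R^7) = G_2/SU_2$. This is $4$-connected, and its only reduced homology below degree $11$ is $H_5 \cong \Z_2$. We will use the following consequences.
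\begin{enumerate}
\item[(G1)] The map $\cG \to BSO_3$ is $5$-connected. In particular $H^4(\cG;\Z) \cong \Z$ is generated by $p_1(E)$. The kernel of the map on $H^6(-;\Z_2)$ has order at most $2$, so it is generated by $w_2^3+w_3^2$, which maps to $w_6(E^\perp) = 0$.
\item[(G2)] We have $\pi_5(\cG) \cong \pi_4(SO_4) \cong \Z_2^2$, and $\pi_6(\cG) \to \pi_5(SO_4)$ is injective. Indeed $\pi_4(G_2) = \pi_5(G_2) = 0$ and $\pi_6(G_2) \cong \Z_3$ (see \cite{mimura}), and the last group comes from $SU_2 \subset SO_4$ because $\pi_6(V_2(\R^7))$ is a $2$-group.
\item[(G3)] Fix a plane $A_0 \in \cG$, and let $K = \cG \setminus \{A_0\}$. Then $K$ is simply connected, and $H_i(K;\Z) = 0$ for $i \geq 6$ by Poincar\'e duality. So it has the homotopy type of a $6$-complex.
\end{enumerate}

Let $\Pi$ be the fourth Postnikov stage of $BSO_3$, and hence of $\cG$. There is a principal fibration $K(\Z,4) \to \Pi \to K(\Z_2,2)$. So a class $x \in H^4(Y;\Z)$ changes a map $c \colon Y \to \Pi$ into a map $c+x$. This has the same $w_2$ and $w_3$, and its $p_1$ is changed by $4x$.

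\begin{lem} \label{lem:lift}
Let $c \colon Y \to \Pi$ come from an oriented $3$-plane bundle with $w_2^3 = w_3^2$. If $Sq^2x = w_2x$ modulo $2$, then $c+x$ lifts to $\cG$ over the $6$-skeleton of $Y$.
\end{lem}

\begin{proof}
We use $\Z_2$ coefficients. In total degree $6$ the Serre spectral sequence of the fibration has generators $w_2^3$, $w_3^2$, $w_2\iota$ and $Sq^2\iota$, where $\iota$ is the fundamental class of the fibre. The transgression of $\iota$ is nonzero, because $H^4(\Pi) = H^4(BSO_3)$ is spanned by $w_2^2$. As $H^*(K(\Z_2,2))$ has no zero divisors, $w_2\iota$ does not survive either. So the kernel of $H^6(\Pi) \to H^6(BSO_3)$ has at most one nonzero element $o$, and this restricts to $Sq^2\iota$. By the K\"unneth formula there is a constant $\varepsilon$ such that
\[
o(c+x) = o(c) + Sq^2x + \varepsilon\, w_2x.
\]
Let $\zeta$ be the universal bundle over $BU_2$. The bundles $\mathfrak{su}(\zeta)$ and $\det\zeta \oplus \R$ both have $w_2 = c_1$, and their Pontryagin classes differ by $4c_2$. The class $o$ vanishes for both, and $Sq^2c_2 = c_1c_2$. Therefore $\varepsilon = 1$.

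By (G2) the obstruction to the lift is pulled back from two classes in $H^6(\Pi)$ that vanish on $\cG$. By (G1) they are combinations of $o$ and $w_2^3+w_3^2$, and both of these vanish for $c+x$.
\end{proof}

\begin{prop} \label{prop:normal}
If $M$ is a closed connected oriented manifold of dimension $n \leq 7$, then there is a map $c \colon M \to K$ such that $TM \oplus c^*E$ is stably trivial.
\end{prop}

\begin{proof}
After multiplying by a torus we may assume that $n=7$. The total Wu class of $M$ is $1+w_2$, so $w(M) = 1+w_2+w_3+w_2^2$. The formula $Sq^2w_4 = w_2w_4+w_6$ then gives $w_3^2 = w_2^3$. For $x \in H^4(M;\Z)$ and $y \in H^1(M;\Z_2)$ we have $w_2xy = Sq^2(xy) = (Sq^2x)y$, so $Sq^2x = w_2x$ by duality.

By Albanese and Milivojevi\'c \cite{am}, every closed oriented manifold of dimension at most $7$ is spin$^h$. That is, there is an oriented $3$-plane bundle $E_0$ over $M$ with $w_2(E_0) = w_2(M)$. Let $c_0 \colon M \to \Pi$ be its class.

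Since $\pi_i(BSO) = 0$ for $5 \leq i \leq 7$, stable oriented bundles over $M$ are classified by maps to the fourth Postnikov stage of $BSO$. So $-TM$ is obtained from $E_0$ by the action of some $x' \in H^4(M;\Z)$. This action changes $w_4$ by $x'$ modulo $2$, and $w_4(-TM) = 0 = w_4(E_0)$, so $x' = 2x$. The map $\pi_4(BSO_3) \to \pi_4(BSO)$ is multiplication by $2$, hence the stable class of $c_0+x$ is $-TM$. By Lemma \ref{lem:lift} it lifts to a map $c \colon M_0 \to \cG$, where $M_0$ is the complement of an open ball in $M$.

We claim that $c$ is null-homotopic on $\partial M_0 = S^6$. The two $3$-plane bundles $\Lambda^\pm c^*E^\perp$ have second Stiefel--Whitney class $w_2(M)$, so they belong to spin$^h$ structures on $M_0$. The quaternionic index is a homomorphism $\Omega_6^{\mathrm{Spin}^h} \to KSp_6(\mathrm{pt}) \cong \Z_2$ (see \cite{fh}, \cite{lawson}). Its value on $S^6$ with an $Sp_1$-bundle is the class of the bundle in $\pi_5(Sp_1) \cong \pi_5(Sp) \cong \Z_2$. So both $3$-plane bundles are trivial on $S^6$, and hence so is $c^*E^\perp$. The claim follows from (G2).

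So $c$ extends to $M$, and by general position it misses $A_0$. The bundle $TM \oplus c^*E$ is stably trivial on $M_0$, and hence on $M$.
\end{proof}

\subsection{Branching on the associative Grassmannian}

\begin{lem} \label{lem:kappa}
There is a map $\kappa \colon K \to X$ with $w_2(\kappa^*\beta) = w_2(E)$ and $p_1(\kappa^*\beta) = 3p_1(E)$.
\end{lem}

\begin{proof}
Let $\eta$ be the universal bundle over $BO_2$, and let $\mathcal S$ be the sphere bundle of $\mathrm{Hom}(\R^3,\eta) = \eta^{\oplus 3}$. Since $S^5/SO_2 = {\C}P^2$, the space $\mathcal S$ is the Borel construction of conjugation on ${\C}P^2$. The homomorphisms of rank $1$ correspond to the real points, so up to homotopy they form ${\R}P^2 \times {\R}P^\infty$, with normal bundle $\gamma$. Their complement is homotopy equivalent to the Grassmannian $\Gamma$ of $2$-planes in $\R^3$. Therefore
\[
X \simeq \mathcal S \cup \mathrm{Cone}(\Gamma).
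\]
Let $\widehat X = BO_2 \cup \mathrm{Cone}(\Gamma)$. Both spaces are simply connected, and the cofibre of $X \to \widehat X$ is the Thom space of the nonorientable bundle $\eta^{\oplus 3}$. So the pair $(\widehat X,X)$ is $5$-connected, with $\pi_6 \cong \Z_2$. A map from a $6$-complex to $\widehat X$ lifts to $X$ if it annihilates the class
\[
w_2(\eta)^3 \in H^6(\widehat X;\Z_2) = H^6(BO_2;\Z_2).
\]
The bundle $\eta \oplus \det\eta$ is canonically trivial on $\Gamma$, so it defines an oriented $3$-plane bundle $\widehat E$ over $\widehat X$. On $BO_2$ we have $w_2(\widehat E) = w_2(\eta)+w_1(\eta)^2$ and $w_3(\widehat E) = w_1(\eta)w_2(\eta)$, hence
\begin{equation} \label{eq:obstr}
w_2(\eta)^3 = w_2(\widehat E)^3 + w_3(\widehat E)^2 + w_1(\eta)^4\, w_2(\widehat E).
\end{equation}
The last term is the product of a class on $BO_2$ and a class relative to $\Gamma$.

Let $K' \subset K$ be the closed set of planes $A$ with $A \cap A_0 \neq 0$. Two different associative planes have at most a line in common, so these intersections form a line bundle $\ell \subset E$ over $K'$. It extends to a closed neighbourhood $K_1$ of $K'$, as a subbundle of $E$ that projects injectively to $A_0$. In particular $w_1(\ell)^3 = 0$ on $K_1$. Outside $K'$ the bundle $E$ projects injectively to $A_0^\perp \cong \R^4$. So it is induced from $TS^3$, and is trivial there.

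The plane bundle $\ell^\perp \subset E$ over $K_1$, and the trivialisation of $E$ over $\partial K_1$, define a map $(K_1,\partial K_1) \to (BO_2,\Gamma)$. Sending the rest of $K$ into the cone, we get a map $K \to \widehat X$ that induces $E$ from $\widehat E$. It annihilates \eqref{eq:obstr}, by (G1) and because $w_1(\ell^\perp)^4 = w_1(\ell)^4 = 0$. So it lifts to a map $\kappa \colon K \to X$.

By the Thom isomorphism $H^2(X;\Z_2)$ and $H^4(X;\Q)$ are $1$-dimensional. Under ${\C}P^2 \to \mathcal S \to X$ the bundle $\widehat E$ pulls back to the sum of the Hopf bundle and $\R$, and by \eqref{eq:beta} the class $\beta$ pulls back to the stable class of $T{\C}P^2$. So on $X$ we have $w_2(\beta) = w_2(\widehat E)$, and rationally $p_1(\beta) = 3p_1(\widehat E)$. The lemma follows, since $H^4(K;\Z)$ has no torsion.
\end{proof}

\begin{prop} \label{prop:K}
Let $\sigma \in \wt{KO}(S^4)$ have $p_1(\sigma) = 16$. The stable class of $-E$ is induced from $\beta \vee \sigma$ by a map $K \to X \vee S^4$.
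\end{prop}

\begin{proof}
Write $p_1$ and $w_i$ for the classes of $E$. The class $x = -3p_1$ reduces to $w_2^2$, so $Sq^2x = w_3^2 = w_2x$. By Lemma \ref{lem:lift}, (G3) and general position, there is a map $s \colon K \to K$ with $s^*w_2 = w_2$ and $s^*p_1 = -11p_1$. There is also a map $h \colon K \to S^4$ that pulls the generator back to $2p_1$, because on a $6$-complex the only obstruction is $Sq^2$ of this class.

The pair $(X \times S^4, X \vee S^4)$ is $5$-connected, with $\pi_6 \cong H_2(X) \cong \Z_2$. The obstruction to deforming $(\kappa \circ s, h)$ into the wedge is $w_2 \cdot 2p_1 = 0$. The resulting map induces a stable bundle with second Stiefel--Whitney class $w_2$ and Pontryagin class $-33p_1+32p_1 = -p_1$. These are the classes of $-E$. They determine a stable oriented bundle over $K$, since $K$ is a $6$-complex up to homotopy and $H^4(K;\Z)$ has no torsion.
\end{proof}

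\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:spin}}

For $n \leq 2$ both theorems are classical. For $n=3$ they follow from \cite{hilden}, \cite{hirsch}, \cite{montesinos}. For $n=4$ they follow from \cite{iori}, since locally flat PL surfaces in $S^4$ can be smoothed, and PL homeomorphic smooth $4$-manifolds are diffeomorphic.

Let $5 \leq n \leq 7$. By Propositions \ref{prop:normal} and \ref{prop:K} the bundle $TM$ is stably induced from $\beta \vee \sigma$. So $M$ is a branched covering of $S^n$ by Proposition \ref{prop:criterion}.

If $M$ is spin, then the classifying map of the bundle $c^*E$ of Proposition \ref{prop:normal} lifts to $BSp_1 = \mathbb{H}P^\infty$, whose $7$-skeleton is $S^4$. The corresponding $3$-plane bundle over $S^4$ has $p_1 = \pm 4$. So the second part of Proposition \ref{prop:criterion} applies, which proves Theorem \ref{thm:spin}.

Finally let $n \geq 8$, and let $f \colon M \to S^n$ be a branched covering. We argue in the manner of Brand \cite{brand79}, with rational coefficients. The push-forward of $e(\nu_V)$ lies in $H^4(S^n) = 0$, and it restricts to $e(\nu_V)^2$ on $V$. Since $g^*e(\nu_V) = j\,e(\nu_R)$, it follows that $e(\nu_R)^2 = 0$. The bundle $T^RM$ is stably trivial, so if $i \colon R \to M$ denotes the inclusion, then \eqref{eq:beta} and \eqref{eq:p1} give
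\[
p_1(M) = i_!\bigl((1-j^2)\,e(\nu_R)\bigr), \qquad p_1(M)^2 = i_!\bigl((1-j^2)^2\,e(\nu_R)^3\bigr) = 0.
\]
The manifold ${\C}P^2 \times {\C}P^2 \times T^{n-8}$ has $p_1^2 \neq 0$, so it is not a branched covering of $S^n$. \qed

\end{document}
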